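# Linear repetitivity, local rules and self-similarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies aperiodic Delone sets that are linearly repetitive and are determined by local rules. We show that these two properties together force an inflation symmetry. In every dimension, such a set is locally isomorphic to one that becomes self-affine after an arbitrarily small change of shape. In the plane the inflation is a similarity. Thus a planar aperiodic set with perfect local rules is linearly repetitive if and only if it is self-similar up to a change of shape. More generally, any local rule that admits an aperiodic linearly repetitive set also admits a repetitive set that is self-affine up to a change of shape. As an application we answer a question of Lagarias and Pleasants on the linear part of the address map. For linearly repetitive sets its image can be any subspace of the right dimension, but in the presence of perfect local rules it is algebraic.

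## 1. Introduction

There are two natural ways to say that an aperiodic structure is perfectly ordered. The physical one asks that it be determined by *local rules*, so that it can be the ground state of a finite-range interaction [11, 15]. The combinatorial one, proposed by Lagarias and Pleasants [12], asks that it be *linearly repetitive*. The Penrose tilings satisfy both conditions. They also have a third property, which is mentioned in neither: they are self-similar.

The known general theorems start from self-similarity. It implies linear repetitivity [18], and under mild conditions it can be enforced by local rules once the tiles are marked [9, 16]. Going the other way, an inflation has had to be found afresh for each set of tiles, sometimes well hidden, as in [2, 10]. Linear repetitivity alone gives no inflation, as Sturmian sequences show, and local rules alone can enforce very complicated structures [6]. Our object is to prove that the two conditions together do give one.

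Points of Delone sets will carry colours from a finite set, and all identifications respect colours. This covers tilings of finite local complexity, including Wang tilings. Let $B(z;T)$ be the closed ball with centre $z$ and radius $T$, and put $B_T=B(0;T)$. The *$T$-patch* of $X$ at any $x\in\mathbb R^n$ is $(X-x)\cap B_T$. We write
$$(X,x)\approx_U(Y,y)\quad\text{if}\quad (X-x)\cap U=(Y-y)\cap U,$$
and abbreviate $\approx_{B_T}$ to $\approx_T$.

A Delone set is of *finite type* if $X-X$ is locally finite, and *aperiodic* if it has no non-zero period. It is *repetitive* if it is of finite type and each patch occurs at a relatively dense set of centres. The *local isomorphism class* $[[X]]$ consists of the sets with the same patches as $X$.

**Definition 1.1.** A Delone set $X$ is *linearly repetitive*, with constant $C\ge1$, if for all $T\geq 1$ every $T$-patch of $X$ occurs with its centre in every ball of radius $CT$.

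**Definition 1.2.** A set $Y$ is *$r$-legal at $z$* (for $X$) if its $r$-patch at $z$ is an $r$-patch of $X$. It is *$r$-legal* if this holds at every $z$. The set $X$ has *perfect local rules* of radius $r_0$ if every $r_0$-legal set lies in $[[X]]$.

In symbolic terms, $[[X]]$ is then a minimal shift of finite type. We always take $r_0$ to be at least three times the covering radius of $X$.

**Definition 1.3.** A set $Y$ is *locally derivable* from $X$ if there is a $c$ such that $(X,z)\approx_c(X,w)$ implies $(Y,z)\approx_0(Y,w)$. An *inflation* of $Z$ is a linear map $\phi$, with all eigenvalues of modulus greater than $1$, such that $Z$ is locally derivable from $\phi Z$. A repetitive set with an inflation $\phi$ is called *self-affine*. It is *self-similar* if $\phi$ is a similarity for some Euclidean norm.

Such sets are often called pseudo-self-affine. Solomyak [19, Theorem 3.1] proved that a repetitive tiling of finite local complexity with inflation $\phi$ is mutually locally derivable with a self-affine tiling in the strict sense, whose tiles subdivide exactly under a power of $\phi$. This applies to the Voronoi tiling of $Z$.

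A map $f$ on a Delone set $N$ has *local increments* if for each $\ell$ there is a $c$ with the following property: whenever $x,x+u\in N$ and $|u|\le\ell$, the value $f(x+u)-f(x)$ depends only on $u$ and the $c$-patch of $N$ at $x$.

**Definition 1.4.** Let $0<\epsilon\le 1/4$. An *$\epsilon$-deformation* of $Y$ is a set $Z=f(N)$, with the colours of $N$, where:

1. $N$ is a Delone set mutually locally derivable with $Y$;
2. $f-\mathrm{id}$ is $\epsilon$-Lipschitz on $N$;
3. both $f$ and $f^{-1}$ have local increments.

This is a change of tile shapes in the sense of Clark and Sadun [4]. It preserves linear repetitivity and local rules, but may destroy an inflation, so it has to be allowed for. The hat tilings, for instance, arise from a self-similar tiling by a change of shapes [2].

Our main result is the following.

**Theorem 1.1.** *Let $X$ be an aperiodic Delone set in $\mathbb R^n$ with perfect local rules.*

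(i) *If $X$ is linearly repetitive, then for every $\epsilon\in(0,1/4]$ some member of $[[X]]$ has a self-affine $\epsilon$-deformation.*

(ii) *If $n=2$, then $X$ is linearly repetitive if and only if some member of $[[X]]$ has a self-similar deformation.*

Part (i) is the case $r=r_0$ of a result which does not assume perfect rules.

**Theorem 1.2.** *Let $X$ be an aperiodic linearly repetitive Delone set in $\mathbb R^n$. Let $r>0$ and $\epsilon\in(0,1/4]$. Then there is a repetitive $r$-legal set $Y$ with a self-affine $\epsilon$-deformation. The inflation can be chosen with $\|\lambda^{-1}\phi-I\|\le\epsilon$ for some $\lambda>1$.*

So a set of Wang tiles that admits one aperiodic linearly repetitive tiling also admits a hierarchical one. The theorem applies to marked tiles as well. Suppose markings force an aperiodic class $[[X]]$, and one of the marked tilings is linearly repetitive. Then a member of $[[X]]$ is obtained by erasing the markings from a set with a self-affine deformation.

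In §2 we collect facts on return vectors and deformations. In §3 we prove Theorem 1.2. The idea is that $X$ has only finitely many combinatorial descriptions over all scales, so two scales look alike. Reading the description of one scale at the other gives a substitution, and a suitable change of shape makes it linear.

In §4 we show that a locally legal patch has a globally legal core of proportional size. We combine this with a cut-and-paste argument to prove Theorem 1.1(ii).

In §5 we turn to Problem 8.2 of [12], which asks which subspaces occur as the image of the linear part of the address map of a linearly repetitive set. All of them occur, but only algebraic ones are compatible with perfect local rules.

We end this introduction with the related work on which the proofs draw. Describing a pattern by the returns of a large patch goes back to Durand [7] for words and Priebe [17] for tilings. Both characterize self-similarity by a finiteness property of these descriptions. That linear repetitivity bounds their size was exploited in [1, 5, 8]. Finding an inflation as the dominant part of an integer matrix follows the point of view of Thurston [20]. For canonical projection tilings, algebraic restrictions imposed by local rules were found by Levitov [15], Le [13], and Bédaride and Fernique [3]. Our results assume no projection structure.

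## 2. Return vectors and deformations

We begin with an observation of Lenz [14], and include its short proof.

**Lemma 2.1.** *Let $X$ be aperiodic and linearly repetitive with constant $C$. If $T\ge2C$, $x\ne y$ and $(X,x)\approx_T(X,y)$, then $|x-y|>T/(2C)$.*

*Proof.* Put $v=y-x$ and $t=|v|+1$, and suppose $Ct\le T$. For any $z$ there is a $z'\in B(x;Ct)$ with $(X,z')\approx_t(X,z)$. The set $X$ looks the same at the points $z'$ and $z'+v$, hence at $z$ and $z+v$. So $v$ is a period, which is impossible. Therefore $|v|>T/C-1\ge T/(2C)$. ∎

Suppose every point of a segment $[x,y]$, with $x,y\in N$, is within distance $1$ of $N$. If $|x-y|\ge2$, cut the segment into equal pieces of length between $2$ and $4$, and move each cut point to a point of $N$ within distance $1$. This gives a *chain* in $N$ from $x$ to $y$, with steps at most $6$ and total length at most $2|x-y|$. If $|x-y|<2$, the chain is a single step. We use chains on other scales in the same way.

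**Lemma 2.2.** *Let $U$ be $\mathbb R^n$ or an open ball, and let $N$ be a discrete set with $U\subseteq N+B_1$. Call $x,y\in N$ adjacent if $|x-y|<10$. Suppose $c(x,y)\in\mathbb R^m$ is given for adjacent pairs, and that $c(x,y)+c(y,z)=c(x,z)$ for mutually adjacent triples.*

(i) *There is a function $f$ on $N$ with $f(y)-f(x)=c(x,y)$ for all adjacent pairs with midpoint in $U$.*

(ii) *Suppose $m=n$ and $|c(x,y)-(y-x)|\le\eta|y-x|$ for adjacent pairs, where $\eta<1/2$. Then on $\{x\in N:B(x;1)\subset U\}$ the function $f$ agrees with a homeomorphism $F$ of $\mathbb R^n$ for which $F-\mathrm{id}$ is $2\eta$-Lipschitz.*

*Proof.* The open balls of radius $5$ about the points of $N$ cut out a cover of $U$ by convex sets. For this cover $c$ is a Čech $1$-cocycle. Since $U$ is simply connected, $c$ is a coboundary, which is (i).

Summing along chains shows that $f-\mathrm{id}$ is $2\eta$-Lipschitz on the set in (ii). Extend it to $\mathbb R^n$ by Kirszbraun's theorem. The resulting $F$ is a homeomorphism by the contraction principle. ∎

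We call $f$ a *potential* of $c$.

**Lemma 2.3.** *Let $Z=f(N)$ be a deformation of $Y$. There is a $c$ such that, for $x,x'\in N$ and $T\ge0$,*
$$\begin{aligned}(Y,x)\approx_{2T+c}(Y,x')&\ \Longrightarrow\ (Z,f(x))\approx_T(Z,f(x')),\\ (Z,f(x))\approx_{2T+c}(Z,f(x'))&\ \Longrightarrow\ (Y,x)\approx_T(Y,x').\end{aligned}\tag{2.1}$$
*Each of the properties of being aperiodic, repetitive or linearly repetitive holds for $Z$ if and only if it holds for $Y$. If $Y$ is repetitive and has perfect local rules, then so does $Z$.*

*Proof.* Both $f$ and $f^{-1}$ are $2$-Lipschitz, so (2.1) follows by adding their increments along chains. The three equivalences follow from (2.1).

Now let $Y$ be repetitive with perfect local rules. Then $N$ has perfect local rules too. Indeed, the derivation of $Y$ from $N$ turns a set that is legal for $N$ at a large radius into a member of $[[Y]]$, and the reverse derivation recovers that set.

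Let $Z'$ be $R$-legal for $Z$, with $R$ large, and take the covering radius of $Z$ as the unit. For adjacent $u,u'\in Z'$, let $c(u,u')$ be the increment of $f^{-1}$ across the corresponding pair in a copy in $Z$ of the $R$-patch at $u$. Because $f^{-1}$ has local increments, this is well defined and additive on triangles. Lemma 2.2 applies with $\eta=1/3$ and gives a bi-Lipschitz potential $g$.

Near each of its points, $N'=g(Z')$ is a translate of part of $N$, out to a radius that tends to infinity with $R$. So $N'\in[[N]]$ for large $R$. Moreover, the increments of $g^{-1}$ are obtained from the patches of $N'$ by the same rule as those of $f$ from the patches of $N$. Hence every patch of $Z'$ is a patch of $Z$. Since $Z$ is repetitive, $Z'\in[[Z]]$. ∎

We shall also use Theorem 5.1 of [12]. It concerns a linearly repetitive set $X$ and a function $w$ on boxes with three properties:

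- $w(B)=O(\operatorname{vol}B)$;
- $w$ is additive under subdivision;
- $w$ changes by $O(\text{surface area of }B)$ under any translation $t$ with $X\cap(B+t)=(X\cap B)+t$.

It states that $w(B)/\operatorname{vol}B$ converges, uniformly in the position of $B$, as the shortest side of $B$ tends to infinity. Colours make no difference to its proof. The next lemma is a form of Theorem 7.1 of [12].

**Lemma 2.4.** *Let $X$ be linearly repetitive and let $N$ be a Delone set locally derivable from $X$. Let $f:N\to\mathbb R$ have increments determined locally by $X$. Then there is a linear form $L$ with*
$$f(y)-f(x)=L(y-x)+o(|y-x|),$$
*uniformly as $|y-x|\to\infty$.*

*Proof.* Choose a smooth, compactly supported $\psi\ge0$ that is positive on a ball about $0$ whose radius exceeds the covering radius of $N$. Put
$$\tilde f(z)=\sum_{x\in N}\psi(z-x)f(x)\Big/\sum_{x\in N}\psi(z-x).$$
Then $\tilde f-f$ is bounded on $N$. The gradient $\nabla\tilde f(z)$ is bounded and depends only on a patch of $X$ of fixed radius at $z$. So the quoted theorem applies to $w(B)=\int_B\nabla\tilde f$. Let $L$ be the limit.

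The moving average of $\tilde f$ over cubes of side $S$ differs from $\tilde f$ by $O(S)$, and has gradient $L+o(1)$ as $S\to\infty$. Take $S=|y-x|^{1/2}$. ∎

## 3. Linear repetitivity and inflation

In this section we prove Theorem 1.2. Throughout, $X$ is aperiodic and linearly repetitive with constant $C$, and $0\in X$.

For $T\ge2C^2$ and any set $Y$, put
$$\Lambda_T(Y)=\{x:(Y,x)\approx_{T/C}(X,0)\}.$$
These sets decrease as $T$ increases. Every ball of radius $T$ meets $\Lambda_T(X)$. By Lemma 2.1, distinct points of $\Lambda_T(X)$ are more than $T/(2C^2)$ apart.

**Definition 3.1.** The *type* of $x\in\Lambda_T(Y)$ is its $7T$-patch. An *edge* is an ordered pair $(x,y)$ of points of $\Lambda_T(Y)$, possibly equal, with $|y-x|<10T$. Its *symbol* consists of the vector $y-x$ and the types of $x$ and $y$. A *triangle* is a triple $x,y,z$ for which $(x,y)$, $(y,z)$ and $(x,z)$ are edges. Its symbol is the triple of the symbols of these edges.

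All of these data at $x$ are determined by the $20T$-patch at $x$. For $Y=X$, each such patch occurs at a point of $\Lambda_T(X)\cap B_{20CT}$. The numbers of types and symbols in $X$ are therefore bounded independently of $T$.

It follows that every sequence of scales tending to infinity has a subsequence $T_1<T_2<\cdots$ with the following properties.

(a) The types and edge symbols of $X$ at scale $T_k$ are identified with fixed finite sets $\mathcal A$ and $\mathcal E$.

(b) The types at the two ends of each $e\in\mathcal E$, and the set of triangle symbols, do not depend on $k$.

(c) If $T_ks_k(e)$ is the vector of $e$ at scale $T_k$, then $s_k(e)$ converges to a limit $s_\infty(e)$.

We have $s_k(e)=0$ exactly when $(e,e,e)$ is a triangle symbol, and otherwise $|s_k(e)|>1/(2C^2)$. Given $\eta\le1/100$, we may therefore discard initial terms so that
$$|s_k(e)-s_j(e)|\le\eta|s_j(e)|\qquad(e\in\mathcal E,\ \ 1\le j<\infty,\ \ 1\le k\le\infty).\tag{3.1}$$
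Call such a sequence *coherent*, and write $\Lambda_k$ for $\Lambda_{T_k}$.

The next lemma moves a pattern from one scale of a coherent sequence to another, in either direction.

**Lemma 3.1.** *Let $100\le R\le\infty$. Suppose $Y$ is $20T_j$-legal at every point of $B_{RT_j}$, and $0\in\Lambda_j(Y)$. Put $N=\Lambda_j(Y)\cap B_{(R-3)T_j}$. For each $k$ there are a set $\Phi_{jk}Y$ and a map $p:N\to\mathbb R^n$, with $p(0)=0$, such that:*

(i) *$p(y)-p(x)=T_ks_k(e)$ for each edge $(x,y)$ in $N$ with symbol $e$, and $(T_j/T_k)p-\mathrm{id}$ is $2\eta$-Lipschitz;*

(ii) *if $x\in N$ and $|x|\le\frac34RT_j$, then $p(x)\in\Lambda_k(\Phi_{jk}Y)$, and $p(x)$ has the same type in $\mathcal A$ as $x$;*

(iii) *$\Phi_{jk}Y$ is $5T_k$-legal at every point of $B_{RT_k/2}$;*

(iv) *for $100\le R'\le R$, the set $\Phi_{jk}Y\cap B_{R'T_k/2}$ is determined by $Y\cap B_{R'T_j}$.*

By (i) and (ii), $p$ preserves the symbols of edges in the region of (ii).

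*Proof.* Measure lengths in units of $T_j$ before the transfer and $T_k$ after it. By legality, the edges and triangles of $\Lambda_j(Y)\cap B_R$ have symbols that occur in $X$. By (b), $s_k$ is additive on these triangles. Lemma 2.2, with $U$ the open ball of radius $R-1$, now gives (i). It also shows that every point of $B_{0.98(R-4)}$ is within $1.02$ of $p(N)$.

For $x\in N$, let $P_x$ be the patch of radius $7$ that represents the type of $x$ at scale $T_k$, placed with its centre at $p(x)$. If $(x,y)$ is an edge, its symbol occurs in $X$ at scale $T_k$. So $P_x$ and $P_y$ agree on the intersection of their balls.

Let $\Phi_{jk}Y$ be the union of the sets $P_x\cap B(p(x);2)$. These pieces are compatible: if two of the balls meet, then $|x-y|\le4/0.98$, so $(x,y)$ is an edge.

Let $|x|\le3R/4$ and $q\in B(p(x);7)$. Then $q\in B_{0.98(R-4)}$, so $q$ is within $1.02$ of some $p(y)$. Since $|x-y|\le8.02/0.98<10$, the pair $(x,y)$ is an edge. Hence at $q$ the set $\Phi_{jk}Y$ agrees with $P_y$, and so with $P_x$. This proves (ii).

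Every point of $B_{R/2}$ is within $1.02$ of some $p(x)$ with $|x|\le3R/4$, which gives (iii). Finally, $\Phi_{jk}Y\cap B_{R'/2}$ involves only pieces with $|x|\le3R'/4$. Their types and positions are read from chains starting at $0$, for which $Y\cap B_{3R'/4+8}$ suffices. This proves (iv). ∎

Next we find shapes for which the transfer acts linearly. Let
$$H=\{c\in\mathbb R^{\mathcal E}: c(e)+c(e')=c(e'')\text{ for every triangle symbol }(e,e',e'')\}.$$
This is a rational subspace of $\mathbb R^{\mathcal E}$. A *shape* is a map $\mathcal E\to\mathbb R^n$ whose coordinates lie in $H$. All the $s_k$, including $s_\infty$, are shapes. Linear maps of $H$ act on shapes coordinatewise.

If $Y$ is $20T_1$-legal, then by Lemma 2.2 each $c\in H$ has a potential $f_c$ on $\Lambda_1(Y)$. For $Y=X$, let $L_c$ be the linear form that Lemma 2.4 associates to $f_c$.

Suppose $T_k\ge8T_1$, and let $(x,y)$ be an edge of $\Lambda_k(X)\subseteq\Lambda_1(X)$ with symbol $e$. Define
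$$(M_kc)(e)=f_c(y)-f_c(x).\tag{3.2}$$
The types of $x$ and $y$ determine $X$ within distance $T_k$ of the segment $[x,y]$. They therefore determine the symbols along a chain in $\Lambda_1(X)$ from $x$ to $y$. So the right side of (3.2) depends only on $e$. For the same reason, (3.2) holds for any edge of $\Lambda_k(Y)$ with symbol $e$, in any $20T_1$-legal set $Y$. By (b), $M_k$ maps $H$ into $H$. It also preserves $H\cap\mathbb Z^{\mathcal E}$.

**Lemma 3.2.** *For all large $k$ there are a shape $\sigma$ and a linear map $\phi$ of $\mathbb R^n$ such that, with $\lambda=T_k/T_1$,*
$$M_k\sigma=\phi\circ\sigma,\qquad |\sigma(e)-s_1(e)|\le2\eta|s_1(e)|,\qquad\|\lambda^{-1}\phi-I\|\le3\eta.$$
*The other $\dim H-n$ eigenvalues of $M_k$ are $o(T_k)$.*

*Proof.* By Lemma 2.4,
$$(M_kc)(e)=L_c(T_ks_k(e))+o(T_k).$$
So $M_k/T_k$ converges to the map $P:c\mapsto L_c\circ s_\infty$. The image of $P$ lies in the span $W$ of the coordinates of $s_\infty$.

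By (3.1) and Lemma 2.2, $T_1f_{s_\infty}-\mathrm{id}$ is $2\eta$-Lipschitz. The linear part of $f_{s_\infty}$ is thus $T_1^{-1}A$, where $\|A-I\|\le2\eta$. In particular the coordinates of $s_\infty$ are linearly independent, and
$$Ps_\infty=T_1^{-1}A\circ s_\infty .$$
Hence $P$ is invertible on $W$, and $H=W\oplus\ker P$.

For large $k$, therefore, $M_k/T_k$ has $n$ eigenvalues close to those of $T_1^{-1}A$, and the rest tend to $0$. The spectral projection $\Pi_k$ for the first group converges to the projection onto $W$ along $\ker P$. Put $\sigma=\Pi_ks_\infty$. Its coordinates form a basis of an $M_k$-invariant subspace, so $M_k\sigma=\phi\circ\sigma$ for some $\phi$.

As $k\to\infty$ we have $\sigma\to s_\infty$ and $\lambda^{-1}\phi\to A$. The inequalities follow, because all shapes vanish on the symbols with $s_1(e)=0$. ∎

*Proof of Theorem 1.2.* Take a coherent sequence with $\eta\le\min(1/100,\epsilon/4)$. Fix $k$ so large that Lemma 3.2 holds, $\lambda\ge100C$ and $5T_k\ge r$. Write $\Phi=\Phi_{1k}$, with $R=\infty$.

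We first construct $Y$. Let $\mathcal Y$ be the class of $20T_1$-legal sets $Y$ with $0\in\Lambda_1(Y)$. For $Y\in\mathcal Y$, the set $\Phi Y$ is $5T_k$-legal, and it agrees with $X$ on $B_{T_k/C}\supseteq B_{100T_1}$. So $\Phi$ maps $\mathcal Y$ into itself. By Lemma 3.1(iv), if two members of $\mathcal Y$ agree on $B_\rho$ with $\rho\ge100T_1$, their images agree on $B_{2\rho}$.

The sets $\Phi^jX$ are therefore eventually constant on every ball. Their limit $Y$ is $r$-legal, lies in $\mathcal Y$ and satisfies $\Phi Y=Y$.

Put $N=\Lambda_1(Y)$, and let $p:N\to\Lambda_k(Y)\subseteq N$ be the map of Lemma 3.1. The construction gives $\Phi(Y-x)=Y-p(x)$ for $x\in N$. Hence, for $x,x'\in N$ and $\rho\ge100T_1$,
$$(Y,x)\approx_\rho(Y,x')\ \Longrightarrow\ (Y,p(x))\approx_{2\rho}(Y,p(x')).\tag{3.3}$$
Now $p(0)=0$, and $(Y,p(x))\approx_{100T_1}(Y,0)$ for all $x\in N$. So the patch of radius $2^j\cdot100T_1$ at $0$ recurs at every point of $p^{j+1}(N)$. This set is relatively dense, since $p$ extends to a bi-Lipschitz homeomorphism. Thus $Y$ is repetitive.

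We next deform $Y$. Colour each point of $N$ by its $20T_1$-patch, so that $N$ and $Y$ are mutually locally derivable. Let $f$ be the potential of $T_1\sigma$ on $N$ with $f(0)=0$, and put $Z=f(N)$. Then $f-\mathrm{id}$ is $4\eta$-Lipschitz, and $f$ has local increments.

The colour of $x$ lists the edges at $x$ together with their symbols. Distinct edges at $x$ have distinct increments, because $f$ is injective. So for an edge $(x,y)$, the colour of $x$ and the vector $f(y)-f(x)$ determine $y-x$. Adding along chains shows that $f^{-1}$ has local increments. Thus $Z$ is an $\epsilon$-deformation of $Y$, and it is repetitive by Lemma 2.3.

It remains to show that $\phi$ is an inflation of $Z$. If $(x,y)$ is an edge of $N$ with symbol $e$, then $(p(x),p(y))$ is an edge of $\Lambda_k(Y)$ with symbol $e$. By (3.2),
$$f(p(y))-f(p(x))=T_1(M_k\sigma)(e)=\phi\bigl(f(y)-f(x)\bigr).$$
Since $f(0)=p(0)=0$, we obtain
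$$f\circ p=\phi\circ f.\tag{3.4}$$

Suppose $(Z,z)\approx_c(Z,w)$ with $c$ large. Choose $x\in N$ with $f(x)$ nearest to $z$, and let $x'\in N$ satisfy $f(x')=f(x)+w-z$. Applying (2.1), then (3.3), then (2.1) again, and using (3.4), we get
$$(Z,\phi f(x))\approx_{\rho}(Z,\phi f(x')),$$
where $\rho\to\infty$ as $c\to\infty$. The vector $\phi z-\phi f(x)=\phi w-\phi f(x')$ is bounded independently of $c$. For large $c$ we conclude that $(Z,\phi z)\approx_0(Z,\phi w)$, so $Z$ is locally derivable from $\phi Z$.

Finally, all eigenvalues of $\phi$ have modulus at least $(1-3\eta)\lambda>1$. ∎

This also proves Theorem 1.1(i).

## 4. Local rules and self-similarity

In this section we show that, in the plane, local rules prevent an inflation from stretching one direction more than another. The main tool holds in all dimensions. It says that the errors in a locally legal patch cannot reach a central part of proportional size.

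**Theorem 4.1.** *Let $X\subset\mathbb R^n$ be aperiodic and linearly repetitive, with perfect local rules of radius $r_0$. There is a constant $K\ge1$ such that, for $T\ge r_0$, any set that is $r_0$-legal at every point of $B_{KT}$ is $T$-legal at $0$.*

*Proof.* We may assume $0\in X$. We first note a version with no bound on the radius:

$(*)$ for each $T$ there is an $R$ such that a set that is $r_0$-legal throughout $B_R$ is $T$-legal at $0$.

Otherwise take counterexamples with $R\to\infty$, and translate each by at most $r_0$ so that it contains $0$. There are finitely many possibilities for them on each ball. So a subsequence converges to an $r_0$-legal set that is not $(T+r_0)$-legal, contrary to hypothesis.

We claim that there is a $K_1\ge1$ such that, for all $S\ge r_0$, a set that is $S$-legal throughout $B_{K_1S}$ is $2S$-legal at $0$. If not, there are counterexamples $Y_k$, with parameters $S_k$, for a sequence of constants tending to infinity. By $(*)$, $S_k\to\infty$.

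Put $T_k=S_k/20$, and pass to a coherent subsequence with $5T_1\ge r_0$. Translate $Y_k$ by at most $T_k$ so that $0\in\Lambda_k(Y_k)$. Then $Y_k$ is $20T_k$-legal throughout $B_{R_kT_k}$, where $R_k\to\infty$, but it is not $41T_k$-legal at $0$.

By Lemma 3.1(iii), $\Phi_{k1}Y_k$ is $r_0$-legal throughout $B_{R_kT_1/2}$. By $(*)$, for large $k$ it agrees on $B_{100T_1}$ with a translate $X'$ of $X$. The set $Y'=\Phi_{1k}X'$ is $r_0$-legal, so it lies in $[[X]]$.

Both transfers preserve symbols. Following chains from $0$, we see that the composite of their maps $p$ fixes every point of $\Lambda_k(Y_k)\cap B_{50T_k}$ and preserves its type. Hence $Y_k$ and $Y'$ agree on $B_{41T_k}$. This contradiction proves the claim.

By induction, a set that is $r_0$-legal throughout $B_\rho$ is $2^jr_0$-legal throughout $B_{\rho-2^jK_1r_0}$. The theorem follows with $K=2K_1$. ∎

Let $Z$ have an inflation $\phi$. There is a $c$ such that $(Z,z)\approx_{U+B_c}(Z,w)$ implies $(Z,\phi z)\approx_{\phi U}(Z,\phi w)$, for every set $U$. Put $c'=c\sum_{j\ge0}\|\phi^{-j}\|$. Iterating, we find that for all $i\ge0$ and $t\ge0$,
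$$(Z,z)\approx_{t+c'}(Z,w)\ \Longrightarr\ (Z,\phi^iz)\approx_{\phi^iB_t}(Z,\phi^iw).\tag{4.1}$$

**Theorem 4.2.** *Let $Z\subset\mathbb R^2$ be aperiodic and linearly repetitive, with perfect local rules. Then every inflation of $Z$ is a similarity for some Euclidean norm.*

*Proof.* Suppose the inflation $\phi$ is not. Then the ratio of the singular values of $\phi^i$ is unbounded. For if it were bounded, $|\det\phi|^{-1/2}\phi$ would generate a bounded group, and such a group preserves an inner product.

Fix $i$ for which this ratio $A$ is large. Choose orthonormal coordinates in the domain and in the range so that $\phi^i=\operatorname{diag}(m,m/A)$. Put $q=\lceil A^{2/3}\rceil$. Let $t$ be large in terms of $i$, and put $T=mt$. Let $C$ be the repetitivity constant of $Z$, and let $r_0$ and $K$ be as in Theorem 4.1.

We first find a long thin rectangle that recurs at a small offset. For $0\le j\le q$, choose an occurrence of a fixed $3t$-patch with centre within $3Ct$ of $(0,20Cjt)$. Two of these centres have first coordinates differing by at most $6Ct/q$. Their second coordinates differ by between $14Ct$ and $26Cqt$.

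Apply (4.1) to these two centres, and translate $Z$. We obtain a vector $v=(\alpha,\beta)$ with
$$(Z,0)\approx_Q(Z,v),\qquad Q=[-T,T]\times[-T/A,T/A],$$
$$|\alpha|\le6CT/q,\qquad14CT/A\le\beta\le26CqT/A.\tag{4.2}$$
We may assume that $|\alpha|\le T/8$, $r_0\le T/A$ and $r_0\le T/8$.

Let $Y$ be the set with period $v$ that agrees with $Z$ on the strip $\Sigma=\{u:0\le u_2<\beta\}$. If $u\in\Sigma$ and $|u_1|\le T/2$, then $Y$ and $Z$ agree on $B(u;r_0)$. Indeed, a point $u'$ of this ball below $\Sigma$ lies in $Q$ and has $u'+v\in\Sigma$. A point $u'$ of the ball above $\Sigma$ has $u'-v\in Q\cap\Sigma$.

So $Y$ is $r_0$-legal at every $u$ with $\bigl|u_1-\lfloor u_2/\beta\rfloor\alpha\bigr|\le T/2$. This region contains $B_\rho$, where
$$\rho=\frac T8\min\Bigl(1,\frac\beta{|\alpha|}\Bigr),$$
and $\rho=T/8$ if $\alpha=0$. For fixed $i$ we have $\rho\to\infty$ as $t\to\infty$.

By Theorem 4.1, the $(\rho/K)$-patch of $Y$ at $0$ occurs in $Z$, say at $z$. If $|v|\le\rho/(2K)$, then $(Z,z)\approx_{\rho/(2K)}(Z,z+v)$, and Lemma 2.1 applies. So in all cases
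$$|v|>\frac{\rho}{4KC}.$$
On the other hand, treating the cases $\beta\ge|\alpha|$ and $\beta<|\alpha|$ separately, (4.2) gives
$$\frac{|v|}{\rho}\le16\max\Bigl(\frac\beta T,\frac{\alpha^2}{\beta T}\Bigr)=O\Bigl(\frac qA+\frac A{q^2}\Bigr)=O(A^{-1/3}).$$
The implied constants depend only on $C$. For large $A$ this is a contradiction. ∎

*Proof of Theorem 1.1(ii).* Suppose $X$ is linearly repetitive. By part (i), a member of $[[X]]$ has a self-affine deformation $Z$. By Lemma 2.3, $Z$ is aperiodic and linearly repetitive, and has perfect local rules. So $Z$ is self-similar by Theorem 4.2.

Conversely, let $Z$ be a self-similar deformation of a member of $[[X]]$. Use a norm in which its inflation is a similarity, with ratio $\mu$. There is an $R$ such that every $(1+c')$-patch of $Z$ occurs centred in every ball of radius $R$. By (4.1), every $\mu^i$-patch occurs centred in every ball of radius $\mu^iR$. Thus $Z$ is linearly repetitive, and by Lemma 2.3 so is $X$. ∎

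**Remark.** Theorem 4.2 fails in dimension $4$. If $Z$ is a planar set satisfying its hypotheses, with inflation $\phi$, then $Z\times Z$ is aperiodic and linearly repetitive and has perfect local rules. It has the inflation $\phi\oplus\phi^2$, which is not a similarity.

## 5. Linear repetitivity and the address map

Let $X$ be a Delone set of finite type with $0\in X$. The additive group $[X]$ that it generates is free of finite rank $s$. An *address map* is an isomorphism $a:[X]\to\mathbb Z^s$. If $X$ is linearly repetitive, there is a unique linear map $L:\mathbb R^n\to\mathbb R^s$ with $a(x)=Lx+o(|x|)$ on $X$, by [12, Theorem 7.1] or Lemma 2.4. In this section we determine the possible images of $L$, and show how local rules restrict them.

**Theorem 5.1.** *If $X$ is aperiodic and linearly repetitive and has perfect local rules, then $L(\mathbb R^n)$ is spanned by vectors with algebraic entries.*

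*Proof.* We use the notation of §3. The coordinates $a_1,\dots,a_s$ of $a$ define elements $c_i\in H\cap\mathbb Z^{\mathcal E}$ by $c_i(e)=a_i(T_1s_1(e))$. The form $L_{c_i}$ is the $i$th coordinate of $L$. So the annihilator of $L(\mathbb R^n)$ is
$$\Bigl\{\xi\in\mathbb R^s:\ \sum_i\xi_ic_i\in H_0\Bigr\},\qquad\text{where}\quad H_0=\{c\in H:L_c=0\}=\ker P.$$
It is enough to show that $H_0$ is defined over the algebraic numbers.

For large $k$, the fixed set $Y$ in the proof of Theorem 1.2 lies in $[[X]]$. Hence the potential of $c$ on $\Lambda_1(Y)$ also has linear part $L_c$. By (3.2), the functions $f_{M_kc}$ and $f_c\circ p$ differ by a constant on $\Lambda_1(Y)$. Since $p$ is Lipschitz, $L_c=0$ implies $L_{M_kc}=0$. Thus $H_0$ is invariant under $M_k$.

Now $H_0$ has codimension $n$, and $M_k/T_k\to0$ on $H_0$. By Lemma 3.2, for large $k$ the space $H_0$ is the sum of the generalized eigenspaces of $M_k$ for the eigenvalues of modulus less than $\lambda/2$. As $H$ and $M_k$ are rational, this sum is defined over the algebraic numbers. ∎

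Without local rules there is no restriction at all. This answers Problem 8.2 of [12].

**Theorem 5.2.** *Every $n$-dimensional subspace $V$ of $\mathbb R^s$ is the image of $L$ for some linearly repetitive Delone set in $\mathbb R^n$ and some address map.*

*Proof.* We first construct linearly recurrent sequences with prescribed means. Put $D=\{0,1,2\}^s$ and $b=2\cdot3^s+1$. Any $\omega\in[\frac12,\frac32]^s$ can be written as
$$\omega=\sum_{j\ge0}d_jb^{-j-1},\qquad d_j\in\{3^s,\dots,3^{s+1}\}^s .$$
Choose a word $w_j(1),\dots,w_j(b-1)$ over $D$ whose first $3^s$ letters list $D$ and whose sum is $d_j$. Define $t:\mathbb Z\to D$ by $t(0)=0$ and
$$t\bigl(b^j(i+bm)\bigr)=w_j(i)\qquad(j\ge0,\ 1\le i<b,\ m\in\mathbb Z).$$
The sum of $t$ over an interval of length $m$ is $m\omega+O(\log(m+1))$.

An interval of at most $b^j$ integers contains at most one multiple of $b^j$. Shifting it by a multiple of $b^j$ changes no other letter. Among any $b$ consecutive multiples of $b^j$, every letter of $D$ occurs. So each word of length $\ell$ in $t$ recurs with gaps $O(\ell)$.

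Now choose a complement of $V$ that meets $\mathbb Z^s$ only in $0$; a generic complement will do. Choose linear maps $\pi:\mathbb R^s\to\mathbb R^n$, with this complement as kernel, and $L:\mathbb R^n\to V$ with $\pi L=\mathrm{id}$.

Let $\kappa$ be large. For each standard basis vector $e_i$ of $\mathbb R^n$, write $\kappa Le_i=k_i+\omega_i$ with $k_i\in\mathbb Z^s$ and $\omega_i\in[\frac12,\frac32]^s$. Let $t_i$ be the sequence constructed above for $\omega_i$. Let $h_i:\mathbb Z\to\mathbb Z^s$ vanish at $0$ and have increments $k_i+t_i(m)$. Put
$$h(m_1,\dots,m_n)=\sum_ih_i(m_i),\qquad X=\pi h(\mathbb Z^n).$$

The increments of $\pi h_i$ are $\kappa e_i+O(1)$, uniformly in $\kappa$. So for large $\kappa$, the map $\kappa^{-1}\pi h-\mathrm{id}$ has Lipschitz constant less than $1/2$, and $X$ is a Delone set. A $T$-patch of $X$ is determined by words of length $O(T)$ in $t_1,\dots,t_n$, so $X$ is linearly repetitive.

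Since $t_1$ takes every value in $D$, we have $[X]=\pi(\mathbb Z^s)$. The inverse of $\pi|_{\mathbb Z^s}$ is therefore an address map $a$. For $x=\pi h(m)$ we have $a(x)=h(m)=\kappa Lm+O(\log(|m|+2))$, and hence $a(x)=Lx+O(\log(|x|+2))$. ∎

We close with two questions that our methods leave open.

**Problem 5.1.** Does Theorem 1.1(ii) hold in dimension $3$?

**Problem 5.2.** Can linear repetitivity in Theorem 1.1(i) be weakened to the condition that $X$ is repetitive and has $O(T^n)$ patches of radius $T$ centred at its points?
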